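\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dist}{\operatorname{dist}}

\title{Localization and Convergence of Block-Spin\\Renormalization for Convex Gradient Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the block-spin renormalization trajectory of a massless
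gradient field without a small parameter. The potential is uniformly
convex with a bounded Hessian, of arbitrary contrast, and the dimension is
any \(d\ge2\). Fields with prescribed block averages form an affine space
over a fine-scale kernel. Coupled fluctuation fields on two such spaces
satisfy an exact secant equation, which a kernel-preserving cutoff
localizes. Consequently every renormalized Hamiltonian is generated by an
exponentially decaying interaction. The bounds are uniform in the number of
steps and in the volume, and they hold for all field configurations, so no
large-field region is removed. In infinite volume, the transformation maps
every Gibbs measure with bounded second moments to a Gibbs measure of this
interaction. If the Hessian of the potential is H\"older continuous, the
renormalized Hamiltonians converge to the Gaussian fixed point,
geometrically in the number of steps.
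\end{abstract}

\section{Introduction}
\label{sec:introduction}

A block-spin transformation replaces a lattice field by its rescaled
averages over cubes. The renormalization group of Kadanoff and
Wilson~\cite{kadanoff,wilson-kogut} regards the law of these averages as
the Gibbs measure of a new Hamiltonian and iterates the resulting map. At a
critical point, the iterates should remain of short range and approach a
fixed point, although the correlations have long range. Neither property
follows from a scaling limit of the measure. Both concern conditional
probabilities, and these can lose their locality after a single step. We
ask whether the iteration can be carried out for a critical model that is
not close to a Gaussian one.

We answer this question for the anharmonic crystal, or gradient interface
model, with a uniformly convex potential. Its correlations decay
algebraically, and it is the model for which Gaw\k{e}dzki and Kupiainen
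developed the rigorous block-spin method at weak coupling. We remove the
weak-coupling hypothesis in the convex case and control the renormalized
Hamiltonian on the whole configuration space.

\subsection{Related Work}

\paragraph{Existence of Renormalized Interactions.}
Griffiths and Pearce~\cite{griffiths-pearce} pointed out that real-space
renormalization maps may be ill defined. Van Enter, Fern\'andez, and
Sokal~\cite{vefs} proved that standard transformations, including block
averaging, can map Gibbs measures to non-Gibbsian ones. The cause is a phase
transition in the system constrained by an atypical block-spin
configuration. Haller and Kennedy~\cite{haller-kennedy} exclude this for one
step of particular transformations near an Ising critical point. Bertini,
Cirillo, and Olivieri~\cite{bco} prove existence and convergence of
block-averaged interactions under strong mixing, where the limit is a
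trivial fixed point. These results leave open the iteration at criticality.

\paragraph{Renormalization at Weak Coupling.}
The Gaussian fixed points go back to Bell and Wilson~\cite{bell-wilson}.
Gaw\k{e}dzki and Kupiainen~\cite{gk1980,gk1983} control the trajectory for
small perturbations of the massless Gaussian field, including the dilute
dipole gas and the weak \((\nabla\phi)^4\) model. Their effective
Hamiltonian describes small fields, and regions of large field are treated
by a separate expansion of the Gibbs factor. The method of Brydges and
Yau~\cite{brydges-yau} and its finite-range
successors~\cite{abkm,hilger,adams-koller} cover nonconvex potentials. They
also require a small parameter, and they use a covariance decomposition in
place of block averages.

\paragraph{Convex Models and Homogenization.}
For uniformly convex potentials, Funaki and Spohn~\cite{funaki-spohn}
classify the ergodic Gibbs measures by coupling Langevin dynamics. Naddaf
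and Spencer~\cite{naddaf-spencer} and Giacomin, Olla, and Spohn~\cite{gos}
prove convergence to a Gaussian free field. Armstrong and
Wu~\cite{armstrong-wu} obtain quantitative homogenization estimates and
H\"older continuity of the Hessian of the surface tension. These theorems
need no small parameter. They concern the measure and the free energy, and
they do not construct renormalized interactions.

\subsection{Positioning and Contributions}

Our starting point is the localization argument of Larson and
Persson~\cite{larson-persson} for nonlinear multiscale finite elements. They
minimize a convex energy over the functions with a given coarse projection.
The difference of two constrained minimizers solves a linear secant equation
in the kernel of the projection. A cutoff that preserves this kernel then
gives exponential decay, whatever the size of the states. We replace the
constrained minimizer by the constrained Gibbs measure. Uniformity in the
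state then becomes uniformity in the block-spin configuration, which is the
property that fails in the examples of~\cite{vefs}.

Three further ingredients have known origins. Decay of the Gaussian
fluctuation covariance appears in~\cite{gk1980,balaban}, and its proof by
cutoffs is that of M\aa lqvist and Peterseim~\cite{malqvist-peterseim}. The
coupling of two dynamics through a common noise is taken
from~\cite{funaki-spohn}. Combining such a coupling with an estimate of
Meyers type~\cite{meyers} to compare second derivatives is an idea
of~\cite{armstrong-wu}.

The contributions are the following. To our knowledge, none of them was
available beyond weak coupling.
\begin{enumerate}
\item \textbf{A uniformly local trajectory.}
All renormalized Hamiltonians are uniformly convex in the gradient and have
exponentially decaying interactions, with common constants and no
restriction on the field.

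\item \textbf{Preservation of the Gibbs property.}
One renormalized interaction describes the images of all infinite-volume
Gibbs measures with bounded second moments, whatever their tilt.

\item \textbf{Convergence of the Hamiltonians.}
The trajectory approaches the Gaussian fixed point at a power rate in the
block size. The proof does not use the known central limit theorems.
\end{enumerate}

\subsection{Main Result}

Let \(\phi\) have the Hamiltonian \(\sum_xW(\nabla\phi(x))\) on a torus of
side \(NL\), where \(m\le D^2W\le M\) and \(m>0\). Let \(\psi\) be
\(L^{(d-2)/2}\) times the averages of \(\phi\) over blocks of side \(L\).
Write the density of \(\psi\) as a multiple of \(e^{-H_{L,N}(\psi)}\).
Theorem~\ref{thm:local} gives constants \(C,c>0\), depending only on
\(d,m,M\), such that
\begin{align}
 m\|\nabla\zeta\|_2^2\le D^2H_{L,N}(\psi)[\zeta,\zeta]&\le C\|\nabla\zeta\|_2^2 \label{eq:intro-convex}\\
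 |\partial_a\partial_bH_{L,N}(\psi)|&\le Ce^{-c\dist(a,b)} \label{eq:intro-local}
\end{align}
for all \(L,N,\psi,\zeta\). It also writes \(H_{L,N}\) as a sum of local
terms whose size decays exponentially with their range.
Theorem~\ref{thm:gibbs} identifies the limit \(N\to\infty\) of these terms
with the interaction of the renormalized Gibbs measures.

Now let \(D^2W\) be H\"older continuous, and perform \(j\) steps with a fixed
block side \(\ell\), so that \(L=\ell^j\). Theorem~\ref{thm:convergence}
gives a Gaussian fixed point \(H_{*,N}\) and exponents \(s,\alpha>0\) with
\begin{equation}
 |\partial_a\partial_b(H_{L,N}-H_{*,N})(\psi)|\le C\big(L^{-s}+(L^{-d/2}\|\nabla\psi\|_\infty)^\alpha\big)e^{-c\dist(a,b)} \label{eq:intro-convergence}
\end{equation}
uniformly in the volume. Both Hamiltonians and their first derivatives
vanish at \(\psi=0\). Thus the Gaussian approximation holds for all
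block-spin gradients of size \(o(L^{d/2})\), while
\eqref{eq:intro-convex}--\eqref{eq:intro-local} hold for larger fields as
well.

\subsection{Organization}

Section~\ref{sec:setting} defines the model and the transformation.
Section~\ref{sec:projection} splits a field into a lifted block spin and a
kernel part. Section~\ref{sec:fluctuation} constructs the fluctuation field
and analyzes its secant equation. Section~\ref{sec:interaction} derives the
renormalized interaction, and Section~\ref{sec:convergence} proves its
convergence. Section~\ref{sec:discussion} describes the limits of the
method. Appendix~\ref{sec:appendix} contains the cutoff construction and an
\(\ell^p\) bound.

\section{Gradient Model and Block Setting}
\label{sec:setting}

\subsection{Lattices, Blocks, and Norms}

Let \(d\ge2\) and \(\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)\). We write
\(\|\cdot\|_p\) for unnormalized \(\ell^p\) norms and for the induced
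operator norms. For lattice points, \(|a|\) is the maximum norm; for other
vectors it is the Euclidean norm. Given an integer \(L\ge2\), define the
blocks, the block average, and the block spin by
\begin{equation}
 \Box_a=La+\{0,\ldots,L-1\}^d,\qquad Q\phi(a)=L^{-d}\sum_{x\in\Box_a}\phi(x),\qquad \psi=L^{(d-2)/2}Q\phi \label{eq:block-spin}
\end{equation}
for \(a\in\Z^d\). The Poincar\'e inequality on a cube gives
\begin{equation}
 \|w\|_{\ell^2(\Box_a)}\le L\|\nabla w\|_{\ell^2(\Box_a)}\quad\text{if }Qw(a)=0 \label{eq:block-poincare}
\end{equation}
For \(2\le N<\infty\), coarse fields on \(\T_N=(\Z/N\Z)^d\) are identified
with \(N\)-periodic fields on \(\Z^d\), and fine fields with
\(NL\)-periodic ones. Sums of periodic fields run over one period, except in
weighted norms. The value \(N=\infty\) refers to \(\Z^d\), and \(\dist\) is
the distance on \(\T_N\) or \(\Z^d\).

\subsection{Potential and Gibbs Measures}

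Let \(W:\R^d\to\R\). The measure \(\mu_n\) is the probability measure on
gradients of \(n\)-periodic fields with density proportional to
\(\exp(-\sum_xW(\nabla\phi(x)))\). A tilt \(u\) is included by replacing
\(W\) with \(W(\cdot+u)\).

In infinite volume, a Hamiltonian enters through its energy differences
\(\mathcal H(g;\zeta)\), where \(g\) is a gradient field and \(\zeta\) has
finite support. For the microscopic model,
\(\mathcal H(g;\zeta)=\sum_x[W(g+\nabla\zeta)-W(g)](x)\). A probability
measure on gradient fields is \emph{Gibbs} if the following holds for every
finite set \(\Lambda\). Conditionally on the class
\(g+\{\nabla\zeta:\zeta\in\R^\Lambda\}\), the position \(\zeta\) in that
class has density proportional to \(e^{-\mathcal H(g;\zeta)}\).

\subsection{Renormalized Hamiltonian and Fixed Point}

Let \(\nabla\phi\) have law \(\mu_{NL}\). The field \(\psi\), taken modulo
constants, has a density proportional to \(e^{-H_{L,N}}\), and we normalize
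\(H_{L,N}(0)=0\). Block maps compose, so \(H_{\ell^j,N}\) is the result of
\(j\) steps with block side \(\ell\).

For a positive definite matrix \(\bar a\) and
\(\omega\in[-\pi,\pi]^d\setminus\{0\}\), set
\begin{equation}
 \sigma_*(\omega)=\sum_{z\in\omega+2\pi\Z^d}\frac{|\chi(z)|^2}{z\cdot\bar az},\qquad \chi(z)=\int_{[0,1]^d}e^{iz\cdot x}\,dx,\qquad \kappa_*=\frac1{\sigma_*} \label{eq:fixed-point}
\end{equation}
and \(\kappa_*(0)=0\). The weights \(|\chi(z)|^2\) sum to one by Parseval's
identity, and \(\sigma_*(\omega)\) is comparable to \(|\omega|^{-2}\). Let
\(H_{*,N}\) be the quadratic Hamiltonian whose Hessian is the convolution
with symbol \(\kappa_*\). It describes the averages over unit cubes of the
continuum Gaussian free field with matrix \(\bar a\). It is therefore fixed
by the block-spin transformation.

\subsection{Assumptions}

\begin{assumption}
\label{ass:standing}
\leavevmode
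\begin{enumerate}[label=(A\arabic*),ref=(A\arabic*)]
\item\label{ass:convex} The potential is \(C^2\), and \(m\le D^2W\le M\)
for constants \(0<m\le M<\infty\).
\item\label{ass:holder} There are \(\beta\in(0,1]\) and \(M_\beta\) with
\(|D^2W(y)-D^2W(y')|\le M_\beta|y-y'|^\beta\) for all \(y,y'\).
\end{enumerate}
\end{assumption}

Condition~\ref{ass:convex} holds throughout. Condition~\ref{ass:holder} is
used only in Sections~\ref{subsec:comparison} and~\ref{sec:convergence}.
Constants \(C,c>0\) depend on \(d,m,M\), and in those two sections also on
\(\beta,M_\beta\). They never depend on \(L\), \(N\), or the fields.
Subtracting an affine function from \(W\) does not change the measures.
After doing so and rescaling \(\phi\), we may assume
\begin{equation}
 W(0)=0,\qquad DW(0)=0,\qquad |1-D^2W|\le\lambda:=\frac{M-m}{M+m}<1 \label{eq:normalization}
\end{equation}
where \(1\) also denotes identity matrices and operators.

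\begin{example}[Two anharmonic potentials]
Both conditions hold for \(W(y)=\sum_i(y_i^2/2+t(1+y_i^2)^{1/2})\) with any
\(t\ge0\). They also hold for the dipole gas potential
\(W(y)=\sum_i(y_i^2/2-t\cos y_i)\) in the full convex range \(|t|<1\).
\end{example}

\section{Local Block Projection}
\label{sec:projection}

We first lift block spins to the fine lattice. We then study the orthogonal
projection onto gradients of fields with zero block averages. Nothing in
this section depends on the potential except through \(\lambda\).

\subsection{Lifting of Block Spins}

In one dimension, put \(\vartheta(j)=j/L-3j(L-j)/(L(L+1))\). Then
\(\vartheta(0)=0\), \(\vartheta(L)=1\), and
\(\sum_{j=0}^{L-1}\vartheta(j)=0\). Moreover, \(|\vartheta|\le1\) and
\(L|\nabla\vartheta|\le4\) for \(0\le j<L\). For these \(j\), define
\begin{equation}
 I_1\psi(La+j)=\psi(a)+\vartheta(j)\nabla\psi(a),\qquad S_1\xi(La+j)=L\nabla\vartheta(j)\,\xi(a) \label{eq:lifting}
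\end{equation}
so that \(QI_1=1\) and \(\nabla I_1=L^{-1}S_1\nabla\). In dimension \(d\),
let \(I=I_1\otimes\cdots\otimes I_1\). For coarse and fine vector fields
\(\xi\) and \(g\), set
\begin{equation}
 (U\xi)_i=L^{-d/2}(I_1\otimes\cdots\otimes S_1\otimes\cdots\otimes I_1)\xi_i,\qquad
 (\widetilde Qg)_i=L^{d/2-1}\sum_{j=0}^{L-1}Q[g_i(\cdot+je_i)] \label{eq:vector-maps}
\end{equation}
with \(S_1\) in position \(i\). Both maps couple only neighboring blocks.

\begin{lem}[Splitting of gradients]
\label{lem:splitting}
If \(\psi\) is the block spin of \(\phi\), then
\begin{equation}
 \nabla\psi=\widetilde Q\nabla\phi,\qquad \nabla\phi=U\nabla\psi+\nabla w,\qquad w=\phi-IQ\phi,\qquad Qw=0 \label{eq:splitting}
\end{equation}
For \(1\le p<\infty\), the operator norms satisfy
\begin{equation}
 \|U\|_p\le CL^{d/p-d/2},\qquad \|\widetilde Q\|_p\le CL^{d/2-d/p},\qquad \|\widetilde Q\|_2\le1 \label{eq:map-bounds}
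\end{equation}
\end{lem}

\begin{proof}
The first identity follows by telescoping \(\phi(x+Le_i)-\phi(x)\). The
one-dimensional identities give \(QI=1\) and
\(\nabla(L^{1-d/2}I\psi)=U\nabla\psi\), which prove the others. The kernel
of \(U\) is bounded by \(CL^{-d/2}\). Each component of
\(L^{-d/2}\widetilde Qg\) is an average, in which every fine site has total
weight \(L^{-d}\) after summation over blocks. Jensen's inequality gives
the bounds for \(\widetilde Q\).
\end{proof}

For finite \(N\), let \(\G_N\) be the space of gradients of periodic fields
with zero block averages. Define a free energy on all periodic coarse vector
fields by
\begin{equation}
 \mathcal F_N(\xi)=-\log\int_{\G_N}\exp\Big(-\sum_xW\big((g+U\xi)(x)\big)\Big)\,dg \label{eq:free-energy}
\end{equation}
It is \(C^2\) by dominated convergence. The splitting \eqref{eq:splitting}
is a linear change of variables, so
\begin{equation}
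 H_{L,N}(\psi)=\mathcal F_N(\nabla\psi)-\mathcal F_N(0) \label{eq:hamiltonian}
\end{equation}

\subsection{Decay and Weighted Bounds}

For \(\Lambda\subset\Z^d\), consider the fields \(w\in\ell^2\) that satisfy
\(Qw=0\) and vanish outside the blocks indexed by \(\Lambda\). Their
gradients form a closed subspace of \(\ell^2\) by
\eqref{eq:block-poincare}. Let \(P_\Lambda\) be the orthogonal projection
onto it, and put \(P=P_{\Z^d}\). Write \(\mathbf 1_a\) for multiplication by
the indicator of \(\Box_a\). The next lemma is proved in
Appendix~\ref{sec:appendix}.

\begin{lem}[Kernel projection]
\label{lem:projection}
There are \(C,c>0\) and \(p_0>2\), depending only on \(d\), such that
\begin{equation}
 \|\mathbf 1_aP_\Lambda\mathbf 1_b\|_2\le Ce^{-c|a-b|}\quad\forall\Lambda,a,b,\qquad \|P\|_{p_0}\le C \label{eq:projection}
\end{equation}
\end{lem}

For \(\gamma>0\), let \(\rho_a\) be the weight that equals
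\(e^{-\gamma|a-b|}\) on \(\Box_b\). The space \(\ell^p_\rho\) has the norm
\(\|\rho f\|_p\).

\begin{lem}[Weighted projection bounds]
\label{lem:weighted}
There are \(\gamma>0\) and \(p_1>2\) such that
\begin{equation}
 \|P\|_{\ell^p_\rho}\le2,\qquad \lambda\|P\|_{\ell^p_\rho}\le\lambda_1:=\frac{1+\lambda}2\qquad\forall p\in[2,p_1],\quad\rho\in\{\rho_a,\rho_a^{1/2}\} \label{eq:weighted}
\end{equation}
The \(P_\Lambda\) are uniformly bounded on \(\ell^2_{\rho_a}\). On this
space, \(P\) is a projection onto the gradients of fields with zero block
averages. On \(NL\)-periodic fields, it is the orthogonal projection onto
\(\G_N\).
\end{lem}

\begin{proof}
Since \(\|P\|_2=1\), interpolation with \eqref{eq:projection} gives
\(\limsup_{p\downarrow2}\|P\|_p\le1\). It also gives
\(\|\mathbf 1_aP\mathbf 1_b\|_p\le Ce^{-c|a-b|}\) uniformly for \(p\) near
two. By Young's inequality over the block indices,
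\[
 \|\rho P\rho^{-1}-P\|_p\le C\sum_b(e^{\gamma|b|}-1)e^{-c|b|}\le C\gamma
\]
for small \(\gamma\). This proves \eqref{eq:weighted}. The same computation
with \(p=2\) applies to \(P_\Lambda\).

Let \(Qw=0\) and \(\nabla w\in\ell^2_{\rho_a}\). By
\eqref{eq:block-poincare}, the restrictions of \(w\) to finitely many blocks
converge to \(w\) in \(\ell^2_{\rho_a}\), so \(P\nabla w=\nabla w\). The same
inequality shows that these gradients form a closed subspace, which
therefore contains the range of \(P\).

If \(f\) is periodic, so is \(Pf=\nabla w\), because \(P\) commutes with
block translations. The field \(w(\cdot+NLe_i)-w\) is then constant with
zero block averages, so \(w\) is periodic. By continuity, \(f-Pf\) is
orthogonal to \(\nabla v\) whenever \(v\) has finite support and \(Qv=0\).
Every periodic field with zero block averages is the periodization of such a
\(v\). Hence \(f-Pf\) is orthogonal to \(\G_N\).
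\end{proof}

We fix this \(\gamma\) and measure a coarse vector field near \(a\) by
\begin{equation}
 [\xi]_a=\sum_{b\in\Z^d}e^{-\gamma|a-b|/2}|\xi(b)| \label{eq:local-norm}
\end{equation}
A field is \emph{tempered} if this sum is finite. All polynomially bounded
fields are tempered. The finite range of \(U\) and \eqref{eq:map-bounds}
give
\begin{equation}
 \|\rho_aU\xi\|_p\le\|\rho_a^{1/2}U\xi\|_p\le CL^{d/p-d/2}[\xi]_a,\qquad |(U^*f)(a)|\le C\|\rho_af\|_2 \label{eq:lifting-local}
\end{equation}

\section{Nonlinear Fluctuation Field}
\label{sec:fluctuation}

We realize the constrained measures for all coarse fields and all volumes on
one probability space. Differences between them then solve linear equations.

\subsection{Stationary Reconstruction}

Let \(\mathsf B^\infty(t,x)\), \(t\in\R\), \(x\in\Z^d\), be independent
standard Brownian motions in \(\R^d\). For finite \(N\), restrict this family
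to a cube of \(N^d\) blocks containing all \(\Box_a\) with \(|a|<N/2\), and
let \(\mathsf B^N\) be the periodic extension. Define
\begin{equation}
 O^N(t)=\sqrt2\int_{-\infty}^te^{-(t-t')}\,d\mathsf B^N(t'),\qquad
 \mathcal Tf(t)=\int_{-\infty}^te^{-(t-t')}Pf(t')\,dt' \label{eq:noise}
\end{equation}
For jointly measurable random fields, put
\(\tn f_{p,\rho}=\sup_t(\E\|\rho f(t)\|_p^p)^{1/p}\). By Minkowski's
inequality, \(\mathcal T\) obeys the bounds \eqref{eq:weighted} in these
norms. For tempered \(\xi\), consider the equation
\begin{equation}
 X=PO^N+\mathcal T\big[X-DW(X+U\xi)\big] \label{eq:fixed-point-equation}
\end{equation}

\begin{lem}[Fluctuation field and coarse flux]
\label{lem:reconstruction}
Equation \eqref{eq:fixed-point-equation} has a unique solution with
\(\tn X_{2,\rho_0}<\infty\), and it is stationary in time. Define
\begin{equation}
 G^{N,\xi}=X+U\xi,\qquad J^N_a(\xi)=\big(U^*\E\,DW(G^{N,\xi}(0))\big)(a) \label{eq:flux}
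\end{equation}
Then \(J^N_a(\xi)=J^N_0(\xi(a+\cdot))\), and
\begin{equation}
 \tn{G^{N,\xi}-G^{\infty,\xi}}_{2,\rho_0}+|J_0^N(\xi)-J_0^\infty(\xi)|\le CL^{d/2}e^{-cN} \label{eq:volume}
\end{equation}
If \(N\) is finite and \(\xi\) is \(N\)-periodic, then
\(J^N(\xi)=D\mathcal F_N(\xi)\).
\end{lem}

\begin{proof}
The map \(y\mapsto y-DW(y)\) is \(\lambda\)-Lipschitz. By
\eqref{eq:weighted}, the right side of \eqref{eq:fixed-point-equation} is a
contraction with factor \(\lambda_1\). The law of \(O^N\) is invariant under
time shifts and block translations. Uniqueness therefore gives stationarity
and the translation formula. The fields \(O^N\) and \(O^\infty\) have
variance \(d\) at each site and agree on the blocks with \(|a|<N/2\). Hence
\(\tn{O^N-O^\infty}_{2,\rho_0}\le CL^{d/2}e^{-cN}\). The contraction
property and \eqref{eq:lifting-local} prove \eqref{eq:volume}.

The solution is adapted, since its Picard iterates are, and it satisfies
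\(PX=X\). Differentiating \eqref{eq:fixed-point-equation} in time gives
\begin{equation}
 dX=-P\,DW(X+U\xi)\,dt+\sqrt2\,P\,d\mathsf B^N \label{eq:langevin}
\end{equation}
For periodic data, \(X\) is periodic by uniqueness. By
Lemma~\ref{lem:weighted}, \eqref{eq:langevin} is then the Langevin equation
on the finite-dimensional space \(\G_N\) for the strongly convex energy in
\eqref{eq:free-energy}. Its only invariant law is the normalized integrand
in \eqref{eq:free-energy}. This is the law of \(X(0)\), and differentiation
of \eqref{eq:free-energy} gives the last assertion.
\end{proof}

\subsection{The Secant Equation}

Call a random field \(A(t,x)\) of symmetric matrices \emph{admissible} if
\(|1-A|\le\lambda\) everywhere. For such a field and tempered \(\eta\),
consider
\begin{equation}
 Z=U\eta+\mathcal T\big[(1-A)Z-U\eta\big] \label{eq:response}
\end{equation}

\begin{lem}[Linear response]
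\label{lem:response}
Equation \eqref{eq:response} has a unique solution with
\(\tn Z_{2,\rho_0}<\infty\). For all \(a\) and \(p\in[2,p_1]\),
\begin{equation}
 \tn Z_{p,\rho_a^{1/2}}\le CL^{d/p-d/2}[\eta]_a \label{eq:response-bound}
\end{equation}
The linear map \(\mathcal J[A]\eta=U^*\E[A(0)Z(0)]\) satisfies
\(|(\mathcal J[A]\eta)(a)|\le C[\eta]_a\).
\end{lem}

\begin{proof}
The operator \(\mathcal T(1-A)\) has norm at most \(\lambda_1\) for each of
the norms in \eqref{eq:weighted}. The Neumann series converges in all of
them, and \eqref{eq:lifting-local} gives \eqref{eq:response-bound}. The case
\(p=2\) and the bound for \(U^*\) in \eqref{eq:lifting-local} give the last
estimate.
\end{proof}

\begin{prop}[Exact secant equation and locality]
\label{prop:secant}
For tempered \(\xi,\eta\), the difference \(Z=G^{N,\xi+\eta}-G^{N,\xi}\)
solves \eqref{eq:response} with the admissible tensor
\begin{equation}
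 A=\int_0^1D^2W(G^{N,\xi}+\tau Z)\,d\tau \label{eq:secant}
\end{equation}
In particular, \(J^N(\xi+\eta)-J^N(\xi)=\mathcal J[A]\eta\), and
\begin{equation}
 \tn{G^{N,\xi+\eta}-G^{N,\xi}}_{2,\rho_a}+|J^N_a(\xi+\eta)-J^N_a(\xi)|\le C[\eta]_a \label{eq:locality}
\end{equation}
\end{prop}

\begin{proof}
We have \(DW(G^{N,\xi+\eta})-DW(G^{N,\xi})=AZ\). Subtract the two instances
of \eqref{eq:fixed-point-equation}. The noise cancels and
\eqref{eq:response} remains. Lemma~\ref{lem:response} completes the proof.
\end{proof}

The tensor \eqref{eq:secant} depends on both states and on the noise. Only
its admissibility was used, so the size of \(\xi\) plays no role in
\eqref{eq:locality}.

\subsection{Comparison of Secant Tensors}
\label{subsec:comparison}

Assume \ref{ass:holder}. Fix \(p\in(2,p_1]\) so close to two that the
exponent \(r\) defined by \(1/r=1/2-1/p\) satisfies \(r\ge4\) and
\(\beta r\ge2\). Put \(\alpha=2/r\le1/2\).

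\begin{lem}[Stability of the response]
\label{lem:comparison}
Let \(A,A'\) be admissible, with \(|A-A'|\le M_\beta|Y|^\beta\) pointwise
for a random field \(Y\). Then
\begin{equation}
 |(\mathcal J[A]\eta-\mathcal J[A']\eta)(a)|\le C\big(L^{-d/2}\tn Y_{2,\rho_a}\big)^\alpha[\eta]_a \label{eq:comparison}
\end{equation}
\end{lem}

\begin{proof}
Let \(Z,Z'\) be the two solutions of \eqref{eq:response}, and put
\(f=(A-A')Z'\). Then
\[
 Z-Z'=\mathcal T[(1-A)(Z-Z')-f],\qquad AZ-A'Z'=A(Z-Z')+f
\]
so the left side of \eqref{eq:comparison} is at most
\(C\tn f_{2,\rho_a}\). H\"older's inequality in space and probability gives
\[
 \tn f_{2,\rho_a}\le\tn{A-A'}_{r,\rho_a^{1/2}}\,\tn{Z'}_{p,\rho_a^{1/2}}
\]
Since \(|A-A'|\le2\) and \(\beta r\ge2\), we have
\(|A-A'|^r\le C|Y|^2\). Also \(\rho_a^{r/2}\le\rho_a^2\). The first factor
is therefore at most \(C\tn Y_{2,\rho_a}^{2/r}\). By
\eqref{eq:response-bound}, the second is at most \(CL^{-d/r}[\eta]_a\).
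\end{proof}

\begin{prop}[Decay of the anharmonic part]
\label{prop:derivative}
The flux \(J^N_a\) is differentiable on the tempered fields. Its derivative
has a matrix kernel \(K^N_{ab}(\xi)\), and
\begin{align}
 |K^N_{ab}(\xi)|&\le Ce^{-\gamma|a-b|/2} \label{eq:kernel-bound}\\
 |K^N_{ab}(\xi)-K^N_{ab}(\xi')|&\le C\big(L^{-d/2}[\xi-\xi']_a\big)^\alpha e^{-\gamma|a-b|/2} \label{eq:kernel-holder}\\
 |K^N_{ab}(0)-K^\infty_{ab}(0)|&\le Ce^{-cN}e^{-\gamma|a-b|/2} \label{eq:kernel-volume}
\end{align}
Moreover, \(K^N_{ab}(0)\) depends only on \(a-b\).
\end{prop}

\begin{proof}
Set \(K^N(\xi)=\mathcal J[D^2W(G^{N,\xi})]\). Lemma~\ref{lem:response} gives
its kernel and \eqref{eq:kernel-bound}. Apply Lemma~\ref{lem:comparison} to
\(D^2W(G^{N,\xi})\) and the secant tensor \eqref{eq:secant}, with \(Y=Z\).
By \eqref{eq:locality},
\[
 |J_a^N(\xi+\eta)-J_a^N(\xi)-(K^N(\xi)\eta)(a)|\le CL^{-d\alpha/2}[\eta]_a^{1+\alpha}
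\]
so \(K^N(\xi)\) is the derivative. Its translation invariance at \(\xi=0\)
follows from Lemma~\ref{lem:reconstruction}. For \eqref{eq:kernel-holder},
take \(Y=G^{N,\xi}-G^{N,\xi'}\) and use \eqref{eq:locality}. For
\eqref{eq:kernel-volume}, take \(a=0\) and \(Y=G^{N,0}-G^{\infty,0}\). The
factor \(L^{d/2}\) in \eqref{eq:volume} cancels against the factor
\(L^{-d/2}\) in \eqref{eq:comparison}.
\end{proof}

\section{Localization of the Renormalized Interaction}
\label{sec:interaction}

We integrate the coarse flux to obtain local energy terms. This section uses
only \ref{ass:convex}.

\subsection{Local Terms and Finite Volume}

Let \(\xi^{(n)}\) equal \(\xi\) on \(\{|b|\le n\}\) and zero elsewhere, with
\(\xi^{(-1)}=0\). For \(N\le\infty\) and \(n\ge0\), define
\begin{equation}
 h^N_a(\xi)=\int_0^1\xi(a)\cdot\big(J^N_a(\tau\xi)-J^N_a(0)\big)\,d\tau,\qquad
 \Phi^{L,N}_n(\xi)=h^N_0(\xi^{(n)})-h^N_0(\xi^{(n-1)}) \label{eq:interaction}
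\end{equation}
Thus \(\Phi_n^{L,N}\) depends only on the values \(\xi(b)\) with
\(|b|\le n\).

\begin{thm}[Uniformly local trajectory]
\label{thm:local}
Assume \ref{ass:convex}. For all \(L\ge2\) and \(2\le N\le\infty\),
\begin{equation}
 |\Phi^{L,N}_n(\xi)|\le Ce^{-cn}\sum_{|b|\le n}|\xi(b)|^2\quad\forall\xi \label{eq:interaction-bound}
\end{equation}
and \(\Phi_n^{L,N}\to\Phi_n^{L,\infty}\) pointwise as \(N\to\infty\). For
finite \(N\),
\begin{equation}
 H_{L,N}(\psi)=\sum_{a\in\T_N}\sum_{n\ge0}\Phi^{L,N}_n\big(\nabla\psi(a+\cdot)\big) \label{eq:representation}
\end{equation}
and \eqref{eq:intro-convex}--\eqref{eq:intro-local} hold for every
\(\psi\). The constants depend only on \(d,m,M\).
\end{thm}

\begin{proof}
By \eqref{eq:locality},
\(|\Phi_n^{L,N}(\xi)|\le C|\xi(0)|e^{-\gamma n/2}\sum_{|b|=n}|\xi(b)|\).
This implies \eqref{eq:interaction-bound}, and \eqref{eq:volume} gives the
limit. For tempered \(\xi\), the sum over \(n\) telescopes to
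\(h_0^N(\xi)\). For periodic \(\xi\), Lemma~\ref{lem:reconstruction} gives
\begin{equation}
 \mathcal F_N(\xi)-\mathcal F_N(0)=\sum_{a\in\T_N}\big(J^N_0(0)\cdot\xi(a)+h^N_a(\xi)\big) \label{eq:integrated-flux}
\end{equation}
The linear term sums to zero when \(\xi=\nabla\psi\), which proves
\eqref{eq:representation}.

Apply \eqref{eq:locality} with \(\eta\) supported on one site of the torus.
The entries of \(D^2\mathcal F_N(\xi)\) are then bounded by
\(Ce^{-c\dist(a,b)}\). Together with \eqref{eq:hamiltonian}, this gives
\eqref{eq:intro-local} and the upper bound in \eqref{eq:intro-convex}.
Finally, \(\|\widetilde Q\|_2\le1\) shows that
\(\sum_xW(g(x))-\frac m2\|\widetilde Qg\|_2^2\) is convex in \(g\).
Marginals of log-concave functions are log-concave~\cite{brascamp-lieb}.
Hence \(H_{L,N}(\psi)-\frac m2\|\nabla\psi\|_2^2\) is convex, which is the
lower bound.
\end{proof}

\subsection{The Gibbs Property in Infinite Volume}

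In this subsection, \(J=J^\infty\), and \(\mu\) is a Gibbs measure for \(W\)
with
\begin{equation}
 \sup_x\E_\mu|\nabla\phi(x)|^2<\infty \label{eq:moments}
\end{equation}
It need not be translation invariant. The block-spin gradient
\(\xi=\widetilde Q\nabla\phi\) also has bounded second moments, so it is
almost surely polynomially bounded.

\begin{lem}[Conditional flux]
\label{lem:conditional}
Under \eqref{eq:moments}, \(\E_\mu[U^*DW(\nabla\phi)\mid\xi]=J(\xi)\).
\end{lem}

\begin{proof}
Let \(\nabla\phi\) have law \(\mu\) and be independent of
\(\mathsf B^\infty\). Solve the globally Lipschitz equation
\[
 G_\Lambda(t)=\nabla\phi-\int_0^tP_\Lambda DW(G_\Lambda)\,dt'+\sqrt2\,P_\Lambda\mathsf B^\infty(t)
\]
in \(\ell^2_{\rho_0}\), and write \(G\) for the solution with
\(\Lambda=\Z^d\). For finite \(\Lambda\), this is a Langevin equation on a
finite-dimensional affine space. By the Gibbs property, it starts from its
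invariant law on that space. Hence \(G_\Lambda(t)\) has law \(\mu\).

As \(\Lambda\uparrow\Z^d\), the ranges of \(P_\Lambda\) increase to a dense
subspace of the range of \(P\). Thus \(P_\Lambda\to P\) strongly in
\(\ell^2\). By density and the uniform bound in Lemma~\ref{lem:weighted},
the same holds in \(\ell^2_{\rho_0}\). Gronwall's inequality gives
\(G_\Lambda(t)\to G(t)\) in mean square, so \(G(t)\) has law \(\mu\). Also
\(\widetilde QG(t)=\xi\), since \(\widetilde QP=0\). The pair
\((\xi,G(t))\) therefore has the law of \((\xi,\nabla\phi)\).

Let \(Z=G-G^{\infty,\xi}\), where both fields use the same noise. By
\eqref{eq:splitting} and Lemma~\ref{lem:weighted}, \(PZ=Z\). Subtracting
\eqref{eq:langevin} gives \(\dot Z=-Z+P(1-A)Z\) with an admissible secant
tensor \(A\). By \eqref{eq:weighted},
\[
 \|\rho_0Z(t)\|_2\le e^{-(1-\lambda_1)t}\|\rho_0Z(0)\|_2
\]
and the right side is square integrable. For every bounded measurable \(f\),
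we conclude that
\[
 \E[f(\xi)U^*DW(\nabla\phi)]=\lim_{t\to\infty}\E[f(\xi)U^*DW(G^{\infty,\xi}(t))]=\E[f(\xi)J(\xi)]
\]
at each coarse site.
\end{proof}

For polynomially bounded \(\xi\) and finitely supported \(\zeta\), define
\begin{equation}
 \mathcal H_L(\xi;\zeta)=\sum_{a\in\Z^d}\sum_{n\ge0}\Big[\Phi_n^{L,\infty}\big((\xi+\nabla\zeta)(a+\cdot)\big)-\Phi_n^{L,\infty}\big(\xi(a+\cdot)\big)\Big] \label{eq:energy-difference}
\end{equation}
For each \(n\), only sites within distance \(n+1\) of the support of
\(\zeta\) contribute. The series converges absolutely by
\eqref{eq:interaction-bound}.

\begin{thm}[Preservation of the Gibbs property]
\label{thm:gibbs}
Assume \ref{ass:convex}, and let \(L\ge2\). For every Gibbs measure \(\mu\)
satisfying \eqref{eq:moments}, the law of the block-spin gradient is a Gibbs
measure for \(\mathcal H_L\).
\end{thm}

\begin{proof}
\textbf{Derivative of the energy.} Let \(\xi,\eta\) have finite support.
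Apply \eqref{eq:integrated-flux} to the periodizations of \(\xi+\eta\) and
\(\xi\), subtract, and let \(N\to\infty\). Estimates \eqref{eq:volume} and
\eqref{eq:locality} give
\[
 \sum_a\big(h^\infty_a(\xi+\eta)-h^\infty_a(\xi)\big)=\int_0^1\langle J(\xi+\tau\eta)-J(0),\eta\rangle\,d\tau
\]
Outside the support of \(\eta\), the summand on the left is bounded by
\(C|\xi(a)|[\eta]_a\). Truncation and dominated convergence extend the
identity to polynomially bounded \(\xi\). Since \(J(0)\) is constant in
space,
\begin{equation}
 \mathcal H_L(\xi;\zeta)=\int_0^1\langle J(\xi+\tau\nabla\zeta),\nabla\zeta\rangle\,d\tau \label{eq:energy-flux}
\end{equation}
Together with \eqref{eq:energy-difference}, this shows that
\(\mathcal H_L\) is \(C^1\) in \(\zeta\), with derivative
\((\nabla^*J(\xi+\nabla\zeta))(a)\) with respect to \(\zeta(a)\).

\textbf{Integration by parts.} Fix a finite set \(\Lambda\) and
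\(a\in\Lambda\), and let \(\delta_a\) be the indicator of \(a\). Adding
\(\tau L^{1-d/2}I\delta_a\) to \(\phi\) adds \(\tau U\nabla\delta_a\) to
\(\nabla\phi\) and \(\tau\nabla\delta_a\) to \(\xi\). Let \(f(\xi)\) be the
product of a bounded function of the class of \(\xi\) modulo
\(\nabla\R^\Lambda\) and a smooth compactly supported function of the
position in that class. The Gibbs property of \(\mu\) and
Lemma~\ref{lem:conditional} give
\[
 \E[\partial_af]=\E[f\,\langle DW(\nabla\phi),U\nabla\delta_a\rangle]=\E[f\,(\nabla^*J(\xi))(a)]
\]
Use a countable dense family of test functions. For almost every class, the
conditional law \(\nu\) on \(\R^\Lambda\) then satisfies
\(\partial_a\nu=-(\partial_a\mathcal H_L)\nu\) in distributions, for all
\(a\in\Lambda\). Hence \(e^{\mathcal H_L}\nu\) is a multiple of Lebesgue
measure.
\end{proof}

\section{Convergence to the Gaussian Fixed Point}
\label{sec:convergence}

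Assume \ref{ass:convex} and \ref{ass:holder}, and put
\(\delta=d\alpha/2\). By \eqref{eq:kernel-holder}, the renormalized
Hamiltonian is close to its quadratic part at zero. To identify that part,
we show that it nearly inverts the block-spin covariance. We then compute
the same microscopic covariance with two different block sizes.

\subsection{Covariances and the Quadratic Part}

Hats denote unitary Fourier transforms on a torus, and
\(q_i(k)=e^{ik_i}-1\). All frequencies lie in \((-\pi,\pi]^d\). For
\(n=NL\) and nonzero frequencies \(k\) and \(\omega\) of the fine and coarse
tori, set
\begin{equation}
 \Gamma_n(k)=\E_{\mu_n}|\hat\phi(k)|^2,\qquad \sigma_{L,N}(\omega)=\E_{\mu_n}|\hat\psi(\omega)|^2,\qquad \chi_L(k)=L^{-d}\sum_{x\in\Box_0}e^{ik\cdot x} \label{eq:covariances}
\end{equation}
The Brascamp--Lieb inequality~\cite{brascamp-lieb} gives
\(\operatorname{Var}f\le m^{-1}\E\|Df\|_2^2\) for \(C^1\) functions \(f\) of
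\(\nabla\phi\). Since \(\|\widetilde Q\|_2\le1\), the same inequality holds
for functions of \(\xi=\nabla\psi\). Translation invariance gives
\(\E\xi=0\). In particular,
\begin{equation}
 \E[\xi]_a^2\le C,\qquad |q(\omega)|^2\sigma_{L,N}(\omega)\le C \label{eq:coarse-moments}
\end{equation}
where the first expression is the second moment of \([\xi]_a\).

\begin{lem}[Two-point functions]
\label{lem:two-point}
For the frequencies above,
\begin{gather}
 \frac1{M|q(k)|^2}\le\Gamma_n(k)\le\frac1{m|q(k)|^2} \label{eq:two-point}\\
 \sigma_{L,N}(\omega)=L^{-2}\sum_{Lk\equiv\omega}|\chi_L(k)|^2\Gamma_n(k),\qquad \sum_{Lk\equiv\omega}|\chi_L(k)|^2=1 \label{eq:aliasing}
\end{gather}
where the congruence is modulo \(2\pi\Z^d\).
\end{lem}

\begin{proof}
For \(v=\cos(k\cdot x)\), translation invariance gives
\(\E\langle\phi,v\rangle^2=\Gamma_n(k)\|v\|_2^2\). Since
\(\langle\phi,v\rangle=|q(k)|^{-2}\langle\nabla\phi,\nabla v\rangle\), the
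variance inequality proves the upper bound. Put
\(F=\langle DW(\nabla\phi),\nabla v\rangle\). Integration by parts gives
\(\E[F\langle\phi,v\rangle]=\|v\|_2^2\) and
\(\E F^2\le M\|\nabla v\|_2^2\). The lower bound follows by Cauchy--Schwarz.
Finally, \eqref{eq:block-spin} gives
\(\hat\psi(\omega)=L^{-1}\sum_{Lk\equiv\omega}\chi_L(k)\hat\phi(k)\), and
distinct modes are uncorrelated. The last identity is Parseval's identity on
one block.
\end{proof}

The Hessian \(D^2H_{L,N}(0)=\nabla^*K^N(0)\nabla\) is a convolution with
symbol
\begin{equation}
 \kappa_{L,N}(\omega)=q(\omega)^*\Big(\sum_{a\in\Z^d}K^N_{a0}(0)e^{-i\omega\cdot a}\Big)q(\omega) \label{eq:symbol}
\end{equation}
Let \(R(\xi)=J^N(\xi)-J^N(0)-K^N(0)\xi\) be the anharmonic part of the flux.

\begin{lem}[Approximate inversion]
\label{lem:inversion}
For finite \(N\) and \(\omega\ne0\),
\begin{equation}
 \E|\hat R(\omega)|^2\le CL^{-2\delta},\qquad |\kappa_{L,N}(\omega)\sigma_{L,N}(\omega)-1|\le CL^{-\delta} \label{eq:inversion}
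\end{equation}
\end{lem}

\begin{proof}
Translation invariance gives \(\E\hat R(\omega)=0\). By
\eqref{eq:kernel-holder}, the derivative of \(\hat R(\omega)\) with respect
to \(\xi(b)\), \(b\in\T_N\), is bounded by
\[
 CN^{-d/2}L^{-\delta}\sum_{a\in\Z^d}[\xi]_a^\alpha e^{-\gamma|a-b|/2}
\]
By \eqref{eq:coarse-moments}, its second moment is at most
\(CN^{-d}L^{-2\delta}\). Summation over \(b\) and the variance inequality
prove the first estimate. Next,
\begin{equation}
 \widehat{DH_{L,N}}(\omega)=\kappa_{L,N}(\omega)\hat\psi(\omega)+q(\omega)^*\hat R(\omega) \label{eq:force}
\end{equation}
Multiply by the complex conjugate of \(\hat\psi(\omega)\) and take
expectations. The left side equals one by integration by parts.
Cauchy--Schwarz and \eqref{eq:coarse-moments} bound the last term by
\(CL^{-\delta}\).
\end{proof}

\subsection{The Effective Matrix}

\begin{prop}[Comparison of block sizes]
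\label{prop:effective}
There is a symmetric matrix \(\bar a\), with \(m\le\bar a\le M\), such that
\begin{equation}
 |(k\cdot\bar ak)\Gamma_n(k)-1|\le C(L^{-\delta}+L|k|) \label{eq:effective}
\end{equation}
whenever \(n=NL\) and \(k\) is a frequency with \(0<|k|<\pi/L\).
\end{prop}

\begin{proof}
Let \(\bar a_L\) be the symmetric part of \(\sum_aK^\infty_{a0}(0)\) for
block side \(L\), and put \(\omega=Lk\). Since \(|\omega|\ge2\pi/N\), we
have \(e^{-cN}\le C|\omega|\). Expanding \eqref{eq:symbol} and using
\eqref{eq:kernel-bound} and \eqref{eq:kernel-volume} gives
\[
 \kappa_{L,N}(\omega)=\omega\cdot\bar a_L\omega+O(|\omega|^3)
\]
In \eqref{eq:aliasing}, the weight of \(k\) is \(1-O(|\omega|^2)\). Every
other frequency \(k'\) in that sum has \(|Lk'|\ge\pi\), so
\(L^{-2}\Gamma_n(k')\le C\). Therefore
\[
 \sigma_{L,N}(\omega)=L^{-2}\Gamma_n(k)+O(1),\qquad L^{-2}\Gamma_n(k)\le C|\omega|^{-2}
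\]
Multiply the two expansions and use \eqref{eq:inversion}. After division by
\(\Gamma_n(k)\), the lower bound in \eqref{eq:two-point} yields
\begin{equation}
 |k\cdot\bar a_Lk-\Gamma_n(k)^{-1}|\le C|k|^2(L^{-\delta}+L|k|) \label{eq:two-scale}
\end{equation}
The quantity \(\Gamma_n(k)\) does not depend on the block size. Fix
\(L,L'\) and \(v\in\Z^d\setminus\{0\}\). Take \(k=2\pi v/n\), and let
\(n\to\infty\) through common multiples of \(L\) and \(L'\). Subtracting the
two instances of \eqref{eq:two-scale} gives
\[
 |v\cdot(\bar a_L-\bar a_{L'})v|\le C|v|^2\big(L^{-\delta}+(L')^{-\delta}\big)
\]
Hence \(\bar a_L\) has a limit \(\bar a\), and
\(|\bar a_L-\bar a|\le CL^{-\delta}\). Inserting this in
\eqref{eq:two-scale} proves \eqref{eq:effective}. The same choice of \(k\)
and \eqref{eq:two-point} give \(m\le\bar a\le M\).
\end{proof}

\subsection{Complete Convergence Estimate}

Define \(H_{*,N}\) by \eqref{eq:fixed-point} with this matrix. For
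\(N=\infty\), derivatives of \(H_{L,\infty}\) mean derivatives of the energy
difference \eqref{eq:energy-flux}.

\begin{thm}[Convergence of the renormalized Hamiltonians]
\label{thm:convergence}
Under Assumption~\ref{ass:standing}, fix an integer \(\ell\ge2\) and put
\(s=\min\{\delta,1\}/6\). For all \(L=\ell^j\) with \(j\ge1\), all
\(2\le N\le\infty\), and all \(\psi\) with polynomially bounded gradient,
\begin{equation}
 |\partial_a\partial_b(H_{L,N}-H_{*,N})(\psi)|\le C\big(L^{-s}+(L^{-d/2}[\nabla\psi]_a)^\alpha\big)e^{-c\dist(a,b)} \label{eq:convergence}
\end{equation}
The constant \(C\) may depend on \(\ell\).
\end{thm}

\begin{proof}
\textbf{Symbols.} We first show that
\begin{equation}
 |\kappa_{L,N}(\omega)-\kappa_*(\omega)|\le CL^{-2s}\kappa_*(\omega) \label{eq:symbol-convergence}
\end{equation}
Both symbols vanish at zero and are \(O(|\omega|^2)\), and
\(\kappa_*\ge c|\omega|^2\). We may therefore assume that \(L\) is large and
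\(\omega\ne0\). Let \(N\) be finite, and compare the sums
\eqref{eq:aliasing} and \eqref{eq:fixed-point} with \(z=Lk\).

The weights in each sum add up to one. By \eqref{eq:two-point}, the terms
with \(|z|>L^{1/3}\) contribute at most \(CL^{-2/3}\) to either sum. For the
other terms, apply Proposition~\ref{prop:effective} with the block side
\(L_1=\ell^{\lceil j/3\rceil}\). It divides \(NL\), and
\(L^{1/3}\le L_1\le\ell L^{1/3}\). Since \(|k|\le L^{-2/3}\), we obtain
\[
 L^{-2}\Gamma_{NL}(k)=\frac{1+O(L^{-2s})}{z\cdot\bar az},\qquad
 |\chi_L(k)|^2=|\chi(z)|^2\prod_{i=1}^d\Big(\frac{k_i/2}{\sin(k_i/2)}\Big)^2=|\chi(z)|^2\big(1+O(L^{-4/3})\big)
\]
Because \(\sigma_*\ge c\), it follows that
\(\sigma_{L,N}=\sigma_*(1+O(L^{-2s}))\). Now \eqref{eq:inversion} proves
\eqref{eq:symbol-convergence}. The case \(N=\infty\) follows from
\eqref{eq:kernel-volume} and continuity of the symbols.

\textbf{Kernels.} By Fourier inversion, the entries of
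\(D^2H_{L,N}(0)-D^2H_{*,N}\) are \(O(L^{-2s})\). By \eqref{eq:kernel-bound},
those of \(D^2H_{L,N}(0)\) are bounded by \(Ce^{-c\dist(a,b)}\). Letting
\(j\to\infty\) gives the same bound for \(D^2H_{*,N}\). The geometric mean
of the two estimates proves \eqref{eq:convergence} at \(\psi=0\). For
general \(\psi\), use \(D^2H_{L,N}(\psi)=\nabla^*K^N(\nabla\psi)\nabla\) and
\eqref{eq:kernel-holder}, summed over periodic images when \(N\) is finite.
\end{proof}

\begin{rem}[Convergence of the local terms]
For finite \(N\), the difference \(H_{L,N}-H_{*,N}\) has a representation of
the form \eqref{eq:representation} whose terms satisfy
\eqref{eq:interaction-bound} with the additional factor
\[
 L^{-s}+\Big(L^{-d/2}\max_{|b|\le n}|\xi(b)|\Big)^\alpha
\]
Indeed, replacing \(J^N\) by \(R\) in \eqref{eq:interaction} gives such
terms, by \eqref{eq:kernel-holder}. What remains is a quadratic form with
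an even kernel \(\mathcal K\) of sum zero. It equals
\(-\frac14\sum_{a,b}\mathcal K(b)(\psi(a+b)-\psi(a))^2\), and
\eqref{eq:convergence} at \(\psi=0\) bounds \(\mathcal K\).
\end{rem}

\begin{cor}[Entropy per block]
\label{cor:entropy}
For finite \(N\) and \(L=\ell^j\), let \(\nu_{L,N}\) and \(\nu_{*,N}\) be
the probability measures with Hamiltonians \(H_{L,N}\) and \(H_{*,N}\).
Their relative entropy and total variation distance satisfy
\begin{equation}
 \operatorname{Ent}(\nu_{L,N}\,|\,\nu_{*,N})\le CN^dL^{-4s},\qquad \|\nu_{L,N}-\nu_{*,N}\|_{\rm TV}\le CN^{d/2}L^{-2s} \label{eq:entropy}
\end{equation}
\end{cor}

\begin{proof}
The Gaussian logarithmic Sobolev inequality~\cite{gross} and
\eqref{eq:force} bound the entropy by
\[
 \frac12\sum_{\omega\ne0}\sigma_*\,\E\big|(\kappa_{L,N}-\kappa_*)\hat\psi+q^*\hat R\big|^2
\]
Each summand is \(O(L^{-4s})\), by \eqref{eq:coarse-moments},
\eqref{eq:inversion}, and \eqref{eq:symbol-convergence}. Pinsker's
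inequality gives the second estimate.
\end{proof}

\section{Discussion and Outlook}
\label{sec:discussion}

\subsection{Meaning of the Constants}

All \(j\) steps are estimated at once, as a single transformation with block
side \(\ell^j\). Losses in the constants therefore do not accumulate. The
decay rate and the exponents deteriorate as \(M/m\) increases, because
\eqref{eq:weighted} must then hold with \(\lambda\) close to one. We do not
claim that \(s\) or \(\alpha\) is optimal.

The scale \(L^{d/2}\) in \eqref{eq:convergence} has a direct meaning. A
block-spin gradient of that size changes the microscopic slope by an amount
of order one, and the effective matrix generally depends on the slope.

\subsection{Growth and Nonconvex Potentials}

Both bounds in \ref{ass:convex} are needed for the contraction in
\eqref{eq:fixed-point-equation}. Nonconvex potentials and the quartic
potential are not covered. Our theorems thus complement the weak-coupling
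results of~\cite{gk1983,abkm} and do not contain them. The local terms grow
quadratically, so the Gibbs property is stated for polynomially bounded
configurations, as is necessary for unbounded spins with interactions of
infinite range. The argument also uses the linearity of block averaging,
which makes each constrained system live on an affine space. It gives no
information on nonlinear block-spin rules.

\appendix

\section{Bounds for the Kernel Projection}
\label{sec:appendix}

We prove Lemma~\ref{lem:projection}. All constants depend only on \(d\).

\subsection{Cutoff and Annular Contraction}

This is a lattice version of the argument
in~\cite{malqvist-peterseim,larson-persson}. Define a bubble on \(\Box_a\)
by
\[
 \mathfrak b_a(La+j)=\prod_{i=1}^d\frac{6j_i(L-j_i)}{L^2-1}
\]
and extend it by zero. It has block average one, and
\(\|\nabla\mathfrak b_a\|_2\le CL^{d/2-1}\).

Let \(f\) be supported in \(\Box_b\), and write \(P_\Lambda f=\nabla w\)
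with \(Qw=0\). Layer \(n\) is the union of the blocks \(\Box_a\) with
\(|a-b|=n\). Let \(E_n\) be the sum of \(|\nabla w|^2\) over the layers of
index at least \(n\). Fix \(n\ge0\), and choose \(\eta\) with
\(0\le\eta\le1\) and \(|\nabla_i\eta|\le1/L\), equal to zero up to layer
\(n+1\) and to one from layer \(n+3\) on. Set
\begin{equation}
 v=\eta w-\sum_aQ(\eta w)(a)\,\mathfrak b_a \label{eq:cutoff}
\end{equation}
Then \(Qv=0\), and \(v\) vanishes outside the blocks indexed by \(\Lambda\).
The coefficient of \(\mathfrak b_a\) is zero whenever \(\eta\) is constant
on \(\Box_a\), so only layer \(n+2\) contributes. Hence \(\nabla v=0\) up to
layer \(n\), and \(\nabla v=\nabla w\) from layer \(n+4\) on.

Let \(\mathcal A\) be the union of the three layers in between. We have
\[
 \nabla_i(\eta w)=\eta(\cdot+e_i)\nabla_iw+w\nabla_i\eta,\qquad |Q(\eta w)(a)|\le L^{-d/2}\|w\|_{\ell^2(\Box_a)}
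\]
Together with \eqref{eq:block-poincare}, these give
\(\|\nabla v\|_{\ell^2(\mathcal A)}\le C\|\nabla w\|_{\ell^2(\mathcal A)}\).
Since \(\langle\nabla w,\nabla v\rangle=\langle f,\nabla v\rangle=0\),
\begin{equation}
 E_{n+4}\le C(E_{n+1}-E_{n+4}),\qquad\text{that is,}\qquad E_{n+4}\le\frac C{1+C}E_{n+1} \label{eq:contraction}
\end{equation}
Iteration from \(E_1\le\|f\|_2^2\) proves the first bound in
\eqref{eq:projection}.

\subsection{Stability Above Exponent Two}

Let \(P_0\) be the orthogonal projection onto the closure of
\(\nabla\ell^2(\Z^d)\). It is the Fourier multiplier \(qq^*/|q|^2\), whose
kernel and first differences decay like \(|x|^{-d}\) and \(|x|^{-d-1}\). By
the Calder\'on--Zygmund theorem on \(\Z^d\)~\cite{coifman-weiss}, it is
bounded on \(\ell^p\) for \(1<p<\infty\).

Let \(\G\) be the range of \(P\) in \(\ell^2\), and put
\(T_0=(1-U\widetilde Q)P_0\). By Lemma~\ref{lem:splitting}, \(T_0\) maps
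\(\ell^2\) into \(\G\) and is the identity on \(\G\). Its norms on
\(\ell^{4/3}\), \(\ell^2\), and \(\ell^4\) are bounded uniformly in \(L\).
The self-adjoint operator \(T=T_0T_0^*\) has range in \(\G\) and vanishes on
\(\G^\perp\). For \(g\in\G\),
\[
 \|g\|_2^2=\langle T_0^*g,g\rangle\le\|T_0^*g\|_2\|g\|_2
\]
so \(1\le T\le C_0\) on \(\G\) for some \(C_0\ge2\). Consequently
\begin{equation}
 P=\sum_{n\ge0}C_0^{-1}T(1-C_0^{-1}T)^n \label{eq:neumann}
\end{equation}
Term \(n\) has norm at most \((1-C_0^{-1})^n\) on \(\ell^2\) and at most
\(C^{n+1}\) on \(\ell^4\). By the Riesz--Thorin theorem, these norms are
summable on \(\ell^{p_0}\) for some \(p_0>2\), uniformly in \(L\). This
proves the second bound in \eqref{eq:projection}.

\end{document}
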